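# A POLYNOMIAL CENTER WHICH IS NEITHER DARBOUX INTEGRABLE NOR REVERSIBLE

Claude

*Autonomous unpublished manuscript*

**Abstract.** We disprove the conjecture that every center of a planar polynomial vector field comes from a Liouvillian first integral or from an algebraic symmetry. The counterexample is explicit and has degree four. In every degree $d\ge4$ it lies on a component of the center variety whose very general member has neither property.

## 0. Introduction.

V.I. Arnol'd's question [Aea], on the number of limit cycles born under a small polynomial perturbation, concerns an arbitrary *integrable* polynomial vector field. For Hamiltonian fields it leads to zeros of Abelian integrals. Their number is uniformly bounded ([Kh], [Var]). An explicit bound was found by Grigoriev [Gr] away from the singularities, and by Binyamini, Novikov and Yakovenko [BNY] in general. For Darboux integrable fields one meets pseudo-Abelian integrals ([BM], [N]). More recently, an ineffective bound for the number of limit cycles of all fields of a given degree was announced in [O], and Lundberg [L] obtained of the order of $d^4$ limit cycles by perturbing an integrable field of degree $d$.

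The explicit results all start from a description of the unperturbed field. To answer the question in full, one therefore wants to know which fields are integrable. This is the center problem of Poincaré.

Two general mechanisms producing centers are known: a Liouvillian first integral, and an algebraic symmetry or, more generally, an algebraic reduction to a nonsingular equation. The first accounts for all nondegenerate quadratic centers [D]. Żołądek [Z] conjectured a dichotomy of this kind for cubic fields. The conjecture that the two mechanisms account for all polynomial centers is discussed in [CL, Part I] and [CS].

We show that this general conjecture fails from degree four on (Theorem 0.2, proved as Example 2.2, Theorem 4.5 and Corollary 4.6). As in [Gr], the tools are linear systems of Picard–Fuchs type in several variables and the growth of their solutions along arcs. Here they serve to construct the first integral itself. We obtain no new estimate for the number of limit cycles, and the cubic case of the conjecture remains open.

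We turn to the precise statements. For a real or complex polynomial field $X=X_1\partial_x+X_2\partial_y$, put $\omega_X=X_1dy-X_2dx$. A singular point with invertible linear part is a *Morse point* if it is a nondegenerate critical point of a local holomorphic first integral. By the Poincaré–Lyapunov theorem, every real nondegenerate center is a Morse point. The *center variety* $\mathcal C_d$ consists of the complex fields of degree at most $d$ with a Morse point at the origin and linear part $-y\partial_x+x\partial_y$ there. It is the common zero set of the focal values, so it is an algebraic set defined over $\mathbb Q$.

**Definition 0.1.** i) The field $X$ is *of Darboux type* if $d\omega_X=\eta\wedge\omega_X$ for some closed rational 1-form $\eta$ over $\mathbb C$. The *complexity* is the least possible degree of $\eta$, meaning the largest degree among its numerators and its common denominator.

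ii) A Morse point $c$ is *algebraically reducible* if there are a holomorphic germ $\pi:(\mathbb C^2,c)\to(\mathbb C^2,0)$ and a germ of a holomorphic 1-form $\omega'$, both given by algebraic functions, such that
$$\det d\pi\not\equiv0,\qquad \omega'(0)\neq0,\qquad (\pi^*\omega')(X)=0 .$$
The *complexity* is the least possible degree of the Zariski closure of the graph of $\pi$.

By Singer's theorem [Si], $X$ has a Liouvillian first integral if and only if it is of Darboux type.

**Theorem 0.2.** *The vector field*
$$0.1)\qquad\begin{aligned}
\dot x&=(16x^2-8y)(2y+2x-9x^2)-(8x+1)(16x^2-2y-15xy),\\
\dot y&=(16x^2-8y)(7x^2+2x-15xy)-(8x+1)\left(\tfrac{15}{2}x^3+2x^2-2x+2y+15xy-25y^2\right)
\end{aligned}$$
*has a nondegenerate center at $(-1/8,1/32)$. It has no Liouvillian first integral, and this center is not algebraically reducible.*

*Moreover, for every $d\geq4$ the variety $\mathcal C_d$ has an irreducible component whose members, outside a countable union of proper algebraic subsets, are neither of Darboux type nor algebraically reducible at the origin.*

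Such centers approximate every analytic center (Proposition 2.3 and Theorem 4.5).

**Theorem 0.3.** *Let $F$ be a real analytic germ with a nondegenerate minimum at $c\in\mathbb R^2$, and let $m\ge2$. There is a real polynomial field with a nondegenerate center at $c$ and a local first integral having the same $m$-jet as $F$, which is neither of Darboux type nor algebraically reducible at $c$.*

**Remark 0.4.** Definition 0.1 ii) covers the usual notions of reversibility. Rational reversibility in the sense of [Z] is the case where $\pi$ is a rational map with a fold. Suppose next that the center is reversible with respect to an algebraic involution. In suitable algebraic local coordinates the involution is $(a,b)\mapsto(a,-b)$, and a first integral is $h(a,b^2)$ with $\partial_2h(0)\neq0$. Take $\pi=(a,b^2)$ and $\omega'=dh/\partial_2h$. This form is algebraic because it is determined by the slope of $X$.

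**Remark 0.5.** The linear systems we use come from known geometry. The fields 1.1) below are, up to a change of basis, Saito's logarithmic fields of the icosahedral discriminant, in the form given by Sekiguchi [Se]. Rank two systems on its complement are related to the icosahedral solutions of Painlevé VI [DM] and to Hirzebruch's model [H] of the Hilbert modular surface of $\mathbb Q(\sqrt5)$. The modular foliations of that surface were studied by Mendes and Pereira [MP]. This suggests viewing our first integral as a ratio of periods of abelian surfaces. We neither prove nor use that identification.

Producing a foliation from a section of a flat projective bundle is standard [LP]. The special role of representations which do not factor through a curve is explained in [CSi] and [LPT]. What is new here, to my knowledge, is the use of such sections to create centers, together with the proof that these centers admit no algebraic reduction and are not degenerations of the known ones.

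The article is arranged as follows. In section 1 we write down two linear systems and show that their monodromies are Galois conjugate. In section 2 we construct the centers from the first system. Section 3 derives two rigidity properties from the growth of solutions along algebraic curves. In section 4 they are used to exclude both known mechanisms.

## 1. Two linear systems with Galois conjugate monodromy.

Give the coordinates $w,x,y$ of $\mathbb C^3$ the weights $1,3,5$, and let
$$1.1)\qquad\begin{aligned}
E&=w\partial_w+3x\partial_x+5y\partial_y,\\
V&=3x\partial_w+(2y+2w^2x)\partial_x+(7wx^2+2w^4x)\partial_y,\\
W&=(5y-3w^2x)\partial_w+(7wx^2-2w^2y)\partial_x+\left(\tfrac{15}{2}x^3+2w^4y+2w^3x^2-2w^6x\right)\partial_y .
\end{aligned}$$
Put
$$a_0=2x^2+4w^3x,\qquad a_1=2w^3x-x^2-2wy,\qquad a_2=8w^2(w^3x-x^2-wy).$$
Direct computation gives
$$1.2)\qquad [E,V]=2V,\qquad [E,W]=4W,\qquad [V,W]=a_0E-2wxV .$$
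The determinant of the three fields is the polynomial of weight 15
$$\begin{aligned}\Delta={}&-50y^3+(4w^5-50w^2x)y^2+(225wx^3+60w^4x^2+4w^7x)y\\&-\tfrac{135}{2}x^5-115w^3x^4-10w^6x^3-4w^9x^2 .\end{aligned}$$
It is irreducible, since its restriction to $w=0$ is. Taking Lie derivatives of $E\wedge V\wedge W$ and using 1.2), we see that the three fields are tangent to $\{\Delta=0\}$, and that $V\Delta=2w^2\Delta$. Let $\Omega=\{\Delta\ne0\}\subset\mathbb C^3$.

We identify $\mathbb C^2$ with the plane $w=1$. Write $\delta$ for the restriction of $\Delta$, and $U=\{\delta\neq0\}\subset\mathbb C^2$. The fields $\bar V=V-3xE$ and $\bar W=W-(5y-3x)E$ are tangent to this plane:
$$1.3)\qquad\begin{aligned}
\bar V&=(2y+2x-9x^2)\partial_x+(7x^2+2x-15xy)\partial_y,\\
\bar W&=(16x^2-2y-15xy)\partial_x+\left(\tfrac{15}{2}x^3+2x^2-2x+2y+15xy-25y^2\right)\partial_y .
\end{aligned}$$
Their determinant is $\delta$, and $\bar V\delta=(2-45x)\delta$. The zeros of $\bar V$ are
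$$o_0=(0,0),\qquad o_1=(-2/27,\,8/81),\qquad o_2=(2/5,\,8/25).$$
Set $(\mu_1,m_1)=(8/9,3)$ and $(\mu_2,m_2)=(-8/5,5)$.

**Lemma 1.1.** *i) Away from the origin and from the $E$-orbits of $o_1,o_2$, the surface $\Delta=0$ is smooth or has a normal crossing of two branches.*

*ii) For $i=1,2$ there are holomorphic coordinates centered at $o_i$ in which*
$$\bar V=\mu_i(2\xi_1\partial_{\xi_1}+m_i\xi_2\partial_{\xi_2}).$$
*If $\xi_1,\xi_2$ are given the weights $2,m_i$, then $\delta$ vanishes at $o_i$ to weighted order $2m_i$.*

**Proof.** The curve $50y^3+\frac{135}2x^5=0$ is smooth off the origin, which settles i) on $w=0$. The singular points of $\delta=0$ are isolated and preserved by the flow of $\bar V$, so they are zeros of $\bar V$. At $o_0$ the quadratic part $4y^2+4xy-4x^2$ of $\delta$ is nondegenerate. This proves i).

At $o_1$ and $o_2$ the linear part of $\bar V$ has trace $2-33x$ and determinant $270x^2-44x$. Its eigenvalues are therefore $2\mu_i$ and $m_i\mu_i$. They are nonresonant and have a positive ratio, so Poincaré's linearization theorem applies. The weighted order of $\delta$ is the value of $(2-45x)/\mu_i$ at $o_i$, which is $2m_i$. $\Box$

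For $k=1,2$ consider the following system for a column vector $Y=(u,v)^T$:
$$(S_k)\qquad EY=M_EY,\qquad VY=M_VY,\qquad WY=M_WY.$$
Here $M_E=\mathrm{diag}(-k,k)$, and
$$M_V=\begin{pmatrix}0&1\\-2wx&0\end{pmatrix},\quad M_W=\begin{pmatrix}-wx&0\\a_1&wx\end{pmatrix}\qquad(k=1),$$
$$M_V=\begin{pmatrix}0&0\\-2a_0&0\end{pmatrix},\quad M_W=\begin{pmatrix}0&1\\a_2&0\end{pmatrix}\qquad(k=2).$$

**Lemma 1.2.** *Both systems are completely integrable on $\Omega$.*

**Proof.** The integrability conditions involving $E$ hold because of the weights of the entries. The remaining condition is
$$V(M_W)-W(M_V)+M_WM_V-M_VM_W=a_0M_E-2wxM_V .$$
For $k=1$ it amounts to $V(wx)=a_0-a_1$ and $Va_1+2W(wx)=8w^2x^2$. For $k=2$ it amounts to $Va_2+2Wa_0=4wxa_0$. These follow from
$$V(wx)=3x^2+2wy+2w^3x,\qquad Va_1=4w^3y-10xy,\qquad W(wx)=5xy+4w^2x^2-2w^3y,$$
$$Wa_0=28wx^3+52w^2xy-8w^4x^2-8w^5y,$$
$$Va_2=-48wx^3-104w^2xy+32w^4x^2+16w^5y.\qquad\Box$$

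All the matrices have trace zero. Thus $(S_k)$ has a monodromy representation $\rho_k$ with values in $SL_2(\mathbb C)$. We let monodromy matrices act on fundamental matrices from the right.

**Proposition 1.3.** *i) The group $\rho_1(\pi_1(U))$ is Zariski dense in $SL_2(\mathbb C)$.*

*ii) There is a field automorphism $\varphi$ of $\mathbb C$ such that $\rho_2$ is conjugate to $\varphi\circ\rho_1$.*

*iii) Along the smooth part of $\Delta=0$, both systems have logarithmic poles with nilpotent residues.*

**Proof.** Let $\ell$ be the line $w=0$, $x=1$. As a cubic in $y$, the polynomial $\Delta$ has constant leading coefficient, and it has three distinct roots on $\ell$. By the Zariski–van Kampen theorem, $\pi_1(\ell\cap\Omega)\to\pi_1(\Omega)$ is onto. On $\ell$ we have
$$10y^2E-15yV+9W=\left(50y^3+\tfrac{135}2\right)\partial_y ,$$
and the corresponding combinations of matrices, for $k=1,2$, are
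$$\begin{pmatrix}-10y^2&-15y\\-9&10y^2\end{pmatrix},\qquad \begin{pmatrix}-20y^2&9\\60y&20y^2\end{pmatrix}.$$
Put $t=-\frac{20}{27}y^3$. Replace $v$ by $v/y$ if $k=1$, and by $yv$ if $k=2$. The systems become
$$1.4)\qquad \frac{dY}{dt}=\left(\frac{R_0}{t}+\frac{R_1}{t-1}\right)Y,$$
where
$$R_0=\begin{pmatrix}0&0\\-\frac2{45}&-\frac13\end{pmatrix},\quad R_1=\begin{pmatrix}-\frac1{15}&-\frac1{10}\\ \frac2{45}&\frac1{15}\end{pmatrix}\qquad(k=1),$$
$$R_0=\begin{pmatrix}0&\frac2{45}\\0&\frac13\end{pmatrix},\quad R_1=\begin{pmatrix}-\frac2{15}&-\frac2{45}\\ \frac25&\frac2{15}\end{pmatrix}\qquad(k=2).$$
In both cases $R_1$ is nilpotent and nonzero, and $R_0+R_1$ is triangular.

Let $T_0,T_1$ be the monodromy matrices of 1.4) around $0$ and $1$, and let $\zeta=e^{2\pi i/15}$. Then $T_1$ is a nontrivial unipotent matrix, $T_0$ has eigenvalues $1,\zeta^{-5k}$, and $T_0T_1$ has eigenvalues $\zeta^{-k},\zeta^{-4k}$. No eigenvalue of $T_0T_1$ is an eigenvalue of $T_0$, so the pair $T_0,T_1$ is irreducible.

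An irreducible pair of $2\times2$ matrices is determined up to conjugation by the eigenvalues of the two matrices and of their product. Hence any automorphism $\varphi$ with $\varphi(\zeta)=\zeta^2$ takes the pair for $k=1$ to a conjugate of the pair for $k=2$. Passing to the triple cover $\ell\cap\Omega-\{y=0\}$ proves ii).

A proper algebraic subgroup of $PGL_2(\mathbb C)$ is finite, reducible, or contained in the normalizer of a torus. None of these contains an irreducible pair with a nontrivial unipotent member. So the projective monodromy group of 1.4) is Zariski dense, and so are its subgroups of finite index. It follows that $\rho_1(\pi_1(\Omega))$ is dense. Now $\Omega-\{w=0\}\cong\mathbb C^*\times U$, and the monodromy along the factor $\mathbb C^*$ is trivial. This gives i).

Finally, suppose $\Delta$ has the local equation $z_1$ or $z_1z_2$. The fields $E,V,W$ are tangent to this divisor and have determinant $\Delta$, so they form a local basis of its logarithmic vector fields. Hence both systems have logarithmic poles there. By integrability, the eigenvalues of the residue are constant on the smooth part of $\Delta=0$, which is connected. They vanish at the points of $\ell$, since $R_1$ is nilpotent. $\Box$

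On $U$ the first component of a solution satisfies
$$1.5)\qquad\begin{aligned}
&\bar Vu=3xu+v,&&\bar Wu=(5y-4x)u&&(k=1),\\
&\bar Vu=6xu,&&\bar Wu=(10y-6x)u+v&&(k=2).
\end{aligned}$$
Given $c\in U$, let $(u_1,v_1)^T$ and $(u_2,v_2)^T$ be the solutions of $(S_k)$ equal at $c$ to $(1,0)^T$ and $(0,1)^T$. Then $u_1v_2-u_2v_1=1$. Put $\Psi_k=u_2/u_1$. By 1.5),
$$\bar W\Psi_1=\bar V\Psi_2=0,\qquad \bar V\Psi_1(c)=\bar W\Psi_2(c)=1 .$$
Thus *$\Psi_1,\Psi_2$ are local coordinates at $c$.*

## 2. Construction of vector fields with a center.

Let $s\in\mathbb R[x,y]$. To a solution of $(S_1)$ on $U$ we attach the function $\sigma=v+su$. Besides 1.5), we have $\bar Vv=-2xu-3xv$ and $\bar Wv=a_1u+(4x-5y)v$. Therefore
$$\bar V\sigma=(s-3x)\sigma+Bu,\qquad \bar W\sigma=(4x-5y)\sigma-Au,$$
where
$$A=x^2-2x+2y+(8x-10y)s-\bar Ws,\qquad B=\bar Vs+6xs-s^2-2x .$$
Equivalently,
$$2.1)\qquad d\sigma=\beta\sigma+\omega u .$$
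Here $\beta,\omega$ are rational 1-forms, regular on $U$, with $\omega(\bar V)=B$ and $\omega(\bar W)=-A$. Define the real polynomial vector field
$$2.2)\qquad X_s=A\bar V+B\bar W .$$
Then $\omega_{X_s}=-\delta\omega$.

**Proposition 2.1.** *Let $c\in U$ be a real singular point of $X_s$ at which the linear part has positive determinant. Then $c$ is a nondegenerate center. A first integral near $c$ is*
$$\Phi=\frac{\sigma_1}{\sigma_2}=\frac{v_1+su_1}{v_2+su_2}.$$

**Proof.** The function $\Phi$ is real analytic near $c$, since $\sigma_2(c)=1$. By 2.1),
$$2.3)\qquad d\Phi=\frac{u_1\sigma_2-u_2\sigma_1}{\sigma_2^2}\,\omega=\frac{\omega}{\sigma_2^2}.$$
So near $c$ the field $X_s$ is the Hamiltonian field of $\Phi$ times a nonvanishing function. The Hessian of $\Phi$ at $c$ then has positive determinant, and $c$ is a nondegenerate extremum of $\Phi$. $\Box$

**Example 2.2.** For the constant $s=1/4$ we get $16A=16x^2-8y$ and $16B=-(8x+1)$. Thus $16X_s$ is the field 0.1). Both $A$ and $B$ vanish at $c=(-1/8,1/32)$, where
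$$\bar V=\left(-\tfrac{21}{64},-\tfrac{21}{256}\right),\qquad \bar W=\left(\tfrac{63}{256},\tfrac{63}{256}\right).$$
These vectors are independent, so $c\in U$. The linear part of 0.1) at $c$ is
$$\frac{21}{64}\begin{pmatrix}-2&8\\-5&2\end{pmatrix}.$$
Its determinant is positive, so $c$ is a center.

**Proposition 2.3.** *Let $F$ be a real analytic germ with a nondegenerate minimum at a real point $c\in U$, with $F(c)=0$, and let $m\ge2$. For a suitable $s$, the field $X_s$ has a nondegenerate center at $c$, and $\Phi$ has the same $m$-jet as $F$.*

**Proof.** The equation $\Phi=F$ has the analytic solution $s=(Fv_2-v_1)/(u_1-Fu_2)$. Replace it by its Taylor polynomial of order $m$ at $c$, and use 2.3). $\Box$

## 3. Growth of solutions along algebraic curves.

An *arc* will mean a germ $\gamma(\tau)=(x(\tau),y(\tau))$, meromorphic at $\tau=0$, with values in $U$ for $\tau\ne0$. Put
$$n=\max\left(0,-\tfrac13\operatorname{ord}x,-\tfrac15\operatorname{ord}y\right).$$
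If $\gamma(0)=o_i$, where $i=1,2$, put
$$e_i=\min\left(\tfrac12\operatorname{ord}\xi_1,\tfrac1{m_i}\operatorname{ord}\xi_2\right),$$
using the coordinates of Lemma 1.1. Otherwise put $e_i=0$. At most one of $n,e_1,e_2$ is nonzero. Finally, let
$$l_k=kn-\tfrac12e_1-\tfrac{2k-1}{2}e_2 .$$

**Lemma 3.1.** *Let $u$ be the first component of a solution of $(S_k)$. Along any arc, as $\tau\to0$ in a sector,*
$$|u(\gamma(\tau))|=O\left(|\tau|^{l_k}\log(1/|\tau|)\right).$$

**Proof.** After substituting a power of $\tau$ for $\tau$, we may assume that $n,e_1,e_2$ are integers.

First consider a holomorphic germ $\tilde\gamma$ in $\mathbb C^3$, lying in $\Omega$ for $\tau\neq0$, whose center is neither the origin nor a point of the orbits of $o_1,o_2$. By Lemma 1.1 i) and the proof of Proposition 1.3 iii), the system has at worst logarithmic poles on a normal crossing divisor near $\tilde\gamma(0)$. The residues there are nilpotent, and they commute by integrability. So the system induced on $\tilde\gamma$ has at most a simple pole, with nilpotent residue. Hence
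$$3.1)\qquad |Y(\tilde\gamma(\tau))|=O(\log(1/|\tau|)).$$
This covers the case $n=e_1=e_2=0$.

If $n>0$, put $\lambda=\tau^n$ and $\tilde\gamma=(\lambda,\lambda^3x,\lambda^5y)$. Its center is a nonzero point of the plane $w=0$. Since $Eu=-ku$, we have $u(\gamma)=\lambda^ku(\tilde\gamma)$, and 3.1) applies.

If $e_i>0$, let $g_\lambda(\xi_1,\xi_2)=(\lambda^2\xi_1,\lambda^{m_i}\xi_2)$. Write $\gamma=g_\lambda\tilde\gamma$ with $\lambda=K\tau^{e_i}$. For a large constant $K$, the center of $\tilde\gamma$ lies in a small linearizing bidisc and differs from $o_i$. Thus 3.1) holds for $\tilde\gamma$. Along an orbit of $g_\lambda$ the system reads
$$\lambda\frac{dY}{d\lambda}=\mu_i^{-1}(M_V-3xM_E)Y=(R+O(\lambda))Y,$$
uniformly in the initial point, where $R$ is the value of the matrix at $o_i$.

The eigenvalues of $M_V-3xM_E$ are $\pm\sqrt{9x^2-2x}$ for $k=1$, and $\pm6x$ for $k=2$. So $R$ has eigenvalues $\pm\kappa$, with $\kappa=1/2$ at $o_1$ and $\kappa=(2k-1)/2$ at $o_2$. Gronwall's inequality in an eigenbasis of $R$ gives $|Y(\gamma)|=O(|\lambda|^{-\kappa}|Y(\tilde\gamma)|)$ when $\arg\lambda$ is bounded. This is the required estimate. $\Box$

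**Definition 3.2.** Let $C$ be a smooth connected affine curve, with smooth compactification $\bar C$, and let $p:C\to U$ be a nonconstant regular map. Each point of $\bar C$ determines an arc. We denote by $\deg_k(p)$ the sum of the numbers $l_k$ over all points of $\bar C$.

Only the points of $\bar C-C$ contribute. Note also that $\sum n>0$, since $p$ is unbounded.

**Lemma 3.3.** *i) For every such $p$, one has $2\deg_1(p)+\deg_2(p)>0$.*

*ii) There is a countable union $Z$ of algebraic curves in $\mathbb C^2$ such that $\deg_k(p)\ge0$, for $k=1,2$, whenever $p(C)\not\subset Z$.*

**Proof.** i) By Lemma 1.1, $\operatorname{ord}\delta\ge-15n+6e_1+10e_2$ on every arc. Hence
$$8l_1+4l_2=16n-6e_1-10e_2\ \ge\ n-\operatorname{ord}\delta .$$
Sum over $\bar C$. The orders of the rational function $\delta\circ p$ add up to zero, and i) follows.

ii) The polynomials in $x,y$ of weighted degree at most $D$ form a space of dimension $D^2/30+O(D)$. Require such a polynomial to vanish to weighted order at least $j/2$ at $o_1$, and at least $(2k-1)j/2$ at $o_2$. The number of linear conditions is
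$$\frac{j^2}{48}+\frac{(2k-1)^2j^2}{80}+O(j)=\frac{k^2j^2}{30}+O(j),$$
where the equality holds for both $k=1$ and $k=2$. So for a suitable constant $K$ and every $j\ge1$, there is a nonzero solution $f_{k,j}$ of weighted degree at most $kj+K$. On every arc,
$$\operatorname{ord}f_{k,j}\ge-jl_k-Kn .$$
Let $Z$ be the union of the curves $f_{k,j}=0$. If $p(C)\not\subset Z$, summation over $\bar C$ gives $\deg_k(p)\ge-(K/j)\sum n$ for all $j$. Let $j\to\infty$. $\Box$

**Proposition 3.4.** *Let $p:C\to U$ be as in Definition 3.2. If the monodromy of $(S_1)$ along $C$ has an invariant line, then $p(C)$ is everywhere tangent to $\bar V$ or everywhere tangent to $\bar W$.*

**Proof.** By Proposition 1.3 ii), the monodromy of $(S_2)$ along $C$ also has an invariant line. For each $k$, take a solution $(u,v)^T$ of $(S_k)$ along $C$ which spans such a line. Analytic continuation multiplies it by constants.

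Suppose $u\not\equiv0$. Near a point of $\bar C$, the function $u$ is a complex power of $\tau$ times a single-valued function, which is meromorphic by Lemma 3.1. So $du/u$ is a meromorphic form on $\bar C$. By the same lemma, its residue at each point has real part at least $l_k$. The residue theorem gives $\deg_k(p)\le0$.

By Lemma 3.3 i), this cannot happen for both values of $k$. So for one of them $u\equiv0$ on $C$, and then $v$ does not vanish. By 1.5), the equality $du=0$ along $C$ says that $C$ is tangent to $\bar W$ if $k=1$, and to $\bar V$ if $k=2$. $\Box$

Fix $c\in U$ and a ball $N\subset U$ around $c$ on which $(\Psi_1,\Psi_2)$ is holomorphic and injective. A loop in $U$ based anywhere in $N$ determines an element of $\pi_1(U,c)$.

**Proposition 3.5.** *Let $S$ be a smooth connected affine surface, and let $p,q:S\to U$ be regular maps which are local biholomorphisms. Let $z_0\in S$ satisfy $p(z_0),q(z_0)\in N$. Suppose that*
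$$\rho_1(p\circ\alpha)=\pm\rho_1(q\circ\alpha)$$
*for every loop $\alpha$ in $S$ based at $z_0$. Then $p=q$.*

**Proof.** By Proposition 1.3 ii), the same relation holds for $\rho_2$. For each $k$, use the solutions of $(S_k)$ normalized at $c$ to form
$$D_k=(u_1\circ p)(u_2\circ q)-(u_2\circ p)(u_1\circ q).$$
Continuation along a loop multiplies the two rows of this determinant by the same unimodular matrix, up to sign. So $D_k^2$ is a single-valued holomorphic function on $S$.

Suppose $D_k\not\equiv0$. Choose $z\in S$ such that $D_k(z)\neq0$, $q(z)\notin Z$, and $x(p(z))\neq-2/27,\,2/5$. Let $C$ be the component through $z$ of a level curve of $x\circ p$.

The map $p$ sends $C$ into a vertical line which misses $o_1$ and $o_2$. Therefore $\deg_k(p|_C)=k\sum n>0$. By Lemma 3.3 ii), $\deg_k(q|_C)\ge0$. By Lemma 3.1, $D_k^2$ is a nonzero meromorphic function on $\bar C$ whose orders add up to at least
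$$2\deg_k(p|_C)+2\deg_k(q|_C)>0 .$$
This is impossible.

Thus $D_1=D_2=0$. This means that $\Psi_k\circ p=\Psi_k\circ q$ near $z_0$ for $k=1,2$, and hence $p=q$. $\Box$

## 4. The centers are neither of Darboux type nor algebraically reducible.

Throughout this section, $s$ is any real polynomial and $c\in U$ is a real nondegenerate center of $X_s$. We shrink the ball $N$ when needed. In particular, $\Phi$ is holomorphic on it.

**Lemma 4.1.** *If $N$ is small enough, no level set of $\Phi$ in $N$ contains a piece of an algebraic curve. In particular, $X_s$ has no nonconstant rational first integral.*

**Proof.** Let $C$ be an irreducible algebraic curve with such a piece. By 2.3), $\omega$ restricts to zero on $C$. By 2.1), $d\sigma=\beta\sigma$ along the smooth part of $C\cap U$. So the solutions with $\sigma=0$ on $C$ form a line invariant under the monodromy along $C$.

By Proposition 3.4, $C$ is invariant under $\bar V$ or under $\bar W$. It therefore lies in $\{AB=0\}$. Neither $A$ nor $B$ vanishes identically, since $c$ is an isolated singular point. So there are only finitely many such curves.

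None of them passes through $c$. Indeed, $\bar V(c)$ and $\bar W(c)$ are nonzero real vectors, while both branches of $\{\Phi=\Phi(c)\}$ have non-real tangents. It remains to shrink $N$ so that it misses these curves. $\Box$

The next argument is the usual comparison of a transversely affine structure with a transversely projective one (cf. [Sc]).

**Proposition 4.2.** *The field $X_s$ is not of Darboux type.*

**Proof.** Suppose it is. Since $\omega$ is a rational multiple of $\omega_{X_s}$, there is a closed rational form $\eta$ with $d\omega=\eta\wedge\omega$.

The pair $(\sigma,u)$ satisfies a rational linear system of trace zero, whose first equation is 2.1). Its integrability gives $d\omega=2\beta\wedge\omega$. So $\beta=\eta/2+h\omega$ with $h$ rational. Put $\sigma^*=u+h\sigma$. The system becomes
$$4.1)\qquad d\sigma=\tfrac12\eta\,\sigma+\omega\,\sigma^*,\qquad d\sigma^*=\theta\,\sigma-\tfrac12\eta\,\sigma^*,$$
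with a rational form $\theta$. Since $d\eta=0$, integrability gives $\omega\wedge\theta=0$ and $d\theta=-\eta\wedge\theta$. Thus $\theta=g\omega$, where $g$ is rational and
$$4.2)\qquad (dg+2g\eta)\wedge\omega=0 .$$

We may arrange that $dg=-2g\eta$. This is clear if $g=0$. Otherwise, by 4.2), the closed form $\eta'=-dg/(2g)$ also satisfies $d\omega=\eta'\wedge\omega$. Repeat the construction with $\eta'$, obtaining a function $g'$. By 4.2) for $g'$ and $\eta'$, the ratio $g'/g$ is a rational first integral. It is constant by Lemma 4.1, and so $dg'=-2g'\eta'$.

Assume then that $dg=-2g\eta$, and let $r$ be a local branch of $\sqrt g$. We have $dr=-r\eta$, and 4.1) yields
$$d(\sigma^*-r\sigma)=-\left(\tfrac12\eta+r\omega\right)(\sigma^*-r\sigma).$$
So the solutions with $\sigma^*=\pm r\sigma$ form one or two lines. These are permuted by the monodromy on a Zariski open subset of $U$, whose fundamental group maps onto $\pi_1(U)$. This contradicts Proposition 1.3 i). $\Box$

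Let $p,q$ now denote the two projections of $\mathbb C^2\times\mathbb C^2$.

**Proposition 4.3.** *Let $\Gamma\subset N\times N$ be a connected, locally closed complex submanifold of dimension two, contained in an algebraic surface. If $\Phi\circ p=\Phi\circ q$ on $\Gamma$, then $\Gamma$ lies in the diagonal.*

**Proof.** The Zariski closure $\bar\Gamma$ is an irreducible surface. Neither projection is constant on it, since $\Phi$ is not constant on an open set.

Suppose $p$ is not dominant on $\bar\Gamma$. Its fiber through a general point of $\Gamma$ is then an algebraic curve. The map $q$ sends this fiber injectively onto an algebraic curve having a piece in a level set of $\Phi$. Lemma 4.1 excludes this. So $p$ is dominant, and likewise $q$.

Choose a smooth affine Zariski open set $S\subset\bar\Gamma$ on which $p,q$ are local biholomorphisms into $U$, and choose $z_0\in S\cap\Gamma$. Continue the identity $\Phi\circ p=\Phi\circ q$ along a loop $\alpha$ in $S$. Its two sides undergo the Möbius transformations given by $\rho_1(p\circ\alpha)$ and $\rho_1(q\circ\alpha)$. These transformations agree on the values of a nonconstant function, so they are equal. Proposition 3.5 now gives $p=q$. $\Box$

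To treat nearby fields as well, we need Morse coordinates on a neighbourhood of fixed size. The construction is that of Mattei and Moussu [MM].

**Lemma 4.4.** *Let $X^j\to X_s$ be complex polynomial fields of bounded degree, with Morse points $c_j\to c$. There are holomorphic charts $(z_1,z_2)$ centered at $c_j$, defined on a fixed ball and converging to a chart centered at $c$, in which $z_1z_2$ is a first integral of $X^j$ for all large $j$.*

**Proof.** The two complex separatrices depend continuously on the field. Straightening them and rescaling, we get converging charts on the closed unit bidisc in which the foliations are
$$z_1dz_2+z_2(1+h_j)dz_1=0,\qquad |h_j|\le1/2 .$$
Take a point with $z_1\ne0$ and $|z_2|<e^{-2\pi}$. Follow its leaf while $z_1$ moves radially to the unit circle, and then along that circle to $1$. On the radial part $|z_2|$ decreases. On the circle it grows at most by the factor $e^\pi$. Let $\Phi_j$ be the final value of $z_2$.

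The holonomy of a separatrix at a Morse point is trivial, so $\Phi_j$ is single-valued. It is bounded, so it extends across $z_1=0$. These functions converge to the one constructed in the same way for $X_s$.

The function $\Phi_j$ is a first integral which vanishes only on the axes, and to first order on $z_2=0$. Near $c_j$ it is a function of a Morse first integral. Hence it equals $z_1z_2$ times a nonvanishing holomorphic function. Absorb this factor into $z_2$ and shrink the domain. $\Box$

**Theorem 4.5.** *Let $X^j$ and $c_j$ be as in Lemma 4.4, and fix $D$. Only finitely many $X^j$ are of Darboux type with complexity at most $D$, or algebraically reducible at $c_j$ with complexity at most $D$. In particular, $X_s$ itself is neither of Darboux type nor algebraically reducible at $c$.*

**Proof.** We pass to subsequences freely.

Suppose first that $d\omega_{X^j}=\eta_j\wedge\omega_{X^j}$, where $\eta_j=\nu_j/f_j$ is closed and $\nu_j,f_j$ have degree at most $D$. Normalize the denominators so that $f_j\to f\neq0$.

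If the forms $\nu_j$ are bounded, a limit of $\eta_j$ shows that $X_s$ is of Darboux type. If they are unbounded, a limit of $\eta_j/\|\nu_j\|$ is a nonzero closed rational form $\theta$ with $\theta\wedge\omega_{X_s}=0$. Then $\omega_{X_s}=h\theta$ with $h$ rational, and the form $dh/h$ shows that $X_s$ is of Darboux type. Both cases contradict Proposition 4.2.

Suppose now that each $c_j$ is algebraically reducible, by a map $\pi_j$ whose graph lies in an irreducible surface $G_j$ of degree at most $D$. The projection of $G_j$ to the target is generically finite, with finitely many one-dimensional fibers. So the fiber product of $G_j$ with itself over the target has dimension two. By Bézout's inequality, the germ $\{\pi_j(z)=\pi_j(z')\}$ therefore lies in a two-dimensional algebraic set $\Sigma_j\subset\mathbb C^4$ of degree at most $D^2$.

We work in the charts of Lemma 4.4, on a small fixed ball $N'$. In the target of $\pi_j$, choose holomorphic coordinates whose first member is a first integral of the nonsingular form $\omega'$. Then
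$$\pi_j=(\phi_j(z_1z_2),\,g_j)$$
for some holomorphic germs $\phi_j,g_j$. Consider the germ at the origin
$$4.3)\qquad \{(z,z'):\ z_1z_2=z_1'z_2',\ \ g_j(z)=g_j(z')\}.$$
It lies in $\Sigma_j$ and is given by two equations, so it has pure dimension two. Its intersection with the plane $\Lambda=\{z'=-z\}$ is given by the single equation $g_j(z)=g_j(-z)$. That intersection therefore contains a curve through the origin.

Choose an irreducible component of 4.3) containing such a curve. Let $\Gamma_j$ be the irreducible component of $\Sigma_j\cap(N'\times N')$ which contains it. By the identity principle, $z_1z_2=z_1'z_2'$ on all of $\Gamma_j$. The closed analytic set $\Gamma_j\cap\Lambda$ has positive dimension at the origin. So it contains a point with $|z|=r$, where $r$ is half the radius of $N'$.

Since the degrees of the $\Sigma_j$ are bounded, the $\Gamma_j$ have uniformly bounded volume on compact sets. Bishop's theorem [B] says that such a sequence of pure two-dimensional analytic sets has a subsequence converging to an analytic set which is empty or of pure dimension two. Call this limit $\Gamma$. By compactness of the Chow variety, $\Gamma$ lies in an algebraic surface. It satisfies $z_1z_2=z_1'z_2'$, and hence $\Phi\circ p=\Phi\circ q$.

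Proposition 4.3, applied to the smooth part of $\Gamma$, shows that $\Gamma$ lies in the diagonal. But $\Gamma$ contains a point $(z,-z)$ with $|z|=r$. This is a contradiction.

The last assertion follows by taking the constant sequence $X^j=X_s$. $\Box$

With Example 2.2, this proves the first part of Theorem 0.2. With Proposition 2.3 it proves Theorem 0.3, after translating the given point into $U$. The remaining part of Theorem 0.2 is the following.

**Corollary 4.6.** *For every $d\ge4$, the variety $\mathcal C_d$ has an irreducible component whose members, outside a countable union of proper algebraic subsets, are neither of Darboux type nor algebraically reducible at the origin.*

**Proof.** After an affine change of coordinates and a rescaling of time, the field 0.1) belongs to $\mathcal C_d$. Let $\mathcal K$ be any irreducible component containing it. It is defined over $\bar{\mathbb Q}$.

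Call a point of $\mathcal K$ generic if it lies in no proper subvariety defined over $\bar{\mathbb Q}$. There are countably many such subvarieties. The generic points are dense in $\mathcal K$ in the Euclidean topology, and $\operatorname{Aut}(\mathbb C/\bar{\mathbb Q})$ permutes them transitively.

Field automorphisms preserve both properties of Definition 0.1, together with their complexities. For reducibility, apply the automorphism to the Taylor coefficients of $\pi$ and $\omega'$. The resulting series are again algebraic, and therefore convergent.

So if one generic point had either property, all generic points would have it with the same complexity. A sequence of generic points converging to 0.1) would then contradict Theorem 4.5. $\Box$
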